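# Algebraicity of real quadratic singular moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** Darmon and Vonk conjectured that rigid meromorphic cocycles for $\mathrm{SL}_2(\mathbb Z[1/p])$ take algebraic values at real quadratic points. We prove that their real quadratic singular moduli are algebraic for any two distinct real quadratic fields in which $p$ is inert, with arbitrary conductors. If $X_0(p)$ has positive genus, one first applies a Hecke operator killing the cusp forms of weight two. We also prove a reciprocity law and a Gross–Zagier factorisation formula.

## 1. Introduction

Fix any prime $p$ and embeddings of $\bar{\mathbb Q}$ into $\mathbb C$ and $\mathbb C_p$. Let $\log$ be the $p$-adic logarithm with $\log p=0$. Put $\Gamma=\mathrm{SL}_2(\mathbb Z[1/p])$, and let $\mathcal M$ be the field of meromorphic functions on the $p$-adic upper half-plane.

Let $\tau_1,\tau_2$ be real quadratic irrationals whose discriminants satisfy $(D_i/p)=-1$. The $D_i$ need not be fundamental or coprime, but we assume that the fields $K_i=\mathbb Q(\tau_i)$ are distinct. Let $H_i$ be the narrow ring class field of discriminant $D_i$, and put
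$$L=K_1K_2,\qquad F=\mathbb Q(\sqrt{D_1D_2}),\qquad H=H_1H_2 .$$
Put $v_i=(\tau_i,1)^t$. Let $\gamma_i$ generate the stabiliser of $\tau_i$ in $\mathrm{SL}_2(\mathbb Z)$ modulo $\pm1$, with $\gamma_iv_i=e_iv_i$ and $e_i>1$. Let $\mathfrak g_i$ be the geodesic from the conjugate $\tau_i'$ to $\tau_i$.

Write $M_m$ for the set of integer matrices of determinant $m$. Following [DV1], define a $\Gamma$-invariant modular symbol with values in $\mathcal M^\times/\mathbb C_p^\times$ by
$$\hat J_m\{r,r'\}(z)=\lim_{n\to\infty}\prod_{b\in M_{mp^{2n}}/\pm\gamma_2^{\mathbb Z}}(z-b\tau_2)^{\{r,r'\}\cdot b\mathfrak g_2},$$
where the exponent is an intersection number. For $m=1$ this is the theta cocycle of $\tau_2$, for $m=p$ it is that of $p\tau_2$, and for $p\nmid m$ it is the $T_m$-translate of $\hat J_1$.

On $\mathrm{SL}_2(\mathbb Z)$, the cocycle $\gamma\mapsto\hat J_m\{\infty,\gamma\infty\}$ lifts to $\mathcal M^\times$, uniquely up to twelfth roots of unity. Evaluating the lift at $\gamma_1$ and then at $z=\tau_1$ gives the *real quadratic singular modulus*
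$$J_m=J_m(\tau_1,\tau_2)\in\mathbb C_p^\times/\mu_{12}.$$
Set $J_0=1$.

### Previous results

Darmon and Vonk [DV1] conjectured that such values are algebraic and factor like the differences of singular moduli in [GZ]. Darmon, Pozzi and Vonk [DPV2] proved algebraicity for the Dedekind–Rademacher cocycle, which has no zeros or poles. Sprehe [S] proved the conjectured antisymmetry of real quadratic singular moduli. Their algebraicity is stated as a conjecture in [DV2] and [S], and I know of no earlier proof.

In the analogous setting of CM points on Shimura curves, Daas [D1, D2] proved and extended a norm formula conjectured by Giampietro and Darmon. His proof uses $p$-adic deformations of Hilbert modular forms in place of complex multiplication, and is our starting point.

### New results

**Theorem A.** *There are $u_m\in\mathbb Q\otimes H^\times$, for $m\ge0$, such that*
$$\sum_{m\ge0}(\log J_m-\log u_m)\,q^m\in M_2(\Gamma_0(p),\mathbb C_p).$$
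*For $m\geq1$ they have the following properties.*

1. *(Reciprocity.) If $g\in\mathrm{Gal}(H/L)$, the elements $g(u_m)$ serve for the pair $(\tau_1^g,\tau_2^g)$.*
2. *(Factorisation.) Let $\mathfrak L$ be a prime of $H$ above $\ell\nmid pD_1D_2$. If $\ell$ is inert in both $K_i$, then $\mathrm{ord}_{\mathfrak L}u_m$ is the finite sum (7.1). Otherwise it is zero.*

Here $\tau_i^g=\beta_i\tau_i$, where $\beta_i\in\mathrm{GL}_2^+(\mathbb Q)$, the entries of $\beta_iv_i$ form a basis of $\mathfrak a_i^{-1}(\mathbb Z+\mathbb Z\tau_i)$, and $\mathfrak a_i$ has Artin symbol $g|_{H_i}$. Reciprocity maps send uniformisers to arithmetic Frobenius elements.

**Corollary B.** *Let $n_m$, for $m\ge1$, be integers, almost all zero, with $\sum n_ma_m(f)=0$ for all $f\in S_2(\Gamma_0(p))$. Then $\prod J_m^{n_m}$ is algebraic, and a positive power of it lies in $H$. This applies to $J_1$ if $p\in\{2,3,5,7,13\}$, and to $J_1/J_p$ if $X_0(p)/w_p$ has genus zero.*

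**Corollary C.** *Let $p\in\{2,3,5,7,13\}$. Let $J$ be a rigid meromorphic cocycle in the sense of [DV1], with divisor supported on the orbits of $\sigma_1,\dots,\sigma_n$. Let $\tau$ be real quadratic with $\mathbb Q(\tau)\ne\mathbb Q(\sigma_j)$ for all $j$, and suppose that $p$ is inert in all these fields. Then $J[\tau]$ is algebraic. A positive power of it lies in the compositum of the narrow ring class fields of $\tau$ and the $\sigma_j$.*

We do not treat equal fields or ramified $p$, and we do not remove the power in the field of definition. In positive genus we prove algebraicity only for the combinations in Corollary B.

### Method

The number $\log J_m$ is a limit of sums of terms $\log x$ with $x\in L$. Deforming the weight of a Hilbert modular form detects only $\log N_{L/F}(x)$. To detect $\log x$, one needs an additive idele class character of $L$ equal to $\log$ at one prime above $p$. The units of $L$ obstruct its existence.

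We construct such a character modulo $p^k$ using auxiliary primes, and deform a weight one theta series in that direction. The key point is that the whole contribution of the auxiliary primes is a classical modular form of weight two (Proposition 5). Letting these primes vary then removes them from the level.

Auxiliary primes come from [TW]. Dasgupta and Kakde [DK] used tame, group-ring-valued deformations to remove a similar norm from the Gross–Stark formula. The Galois calculation follows ideas of [BD, DLR]. Diagonal restriction is used as in [GZ, DPV1, DPV2, D1], and the $F$-valued quadratic form is that of Howard and Yang, as used in [D2].

## 2. Finite products and Eisenstein series

Let $V=M_2(\mathbb Q)$ and $\Lambda=M_2(\mathbb Z)$, and let $V^+$ be the subset where $\det>0$. Identify $V$ with $L$ through $b\mapsto x(b)=\det(v_1,bv_2)$. Write a bar for the conjugation of $L/F$. The Plücker identity gives
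$$\det b=\mathrm{tr}_{F/\mathbb Q}\,Q(x),\qquad Q(x)=\delta x\bar x,\qquad \delta=\frac1{(\tau_1-\tau_1')(\tau_2-\tau_2')}.$$
The group $\mathcal U=e_1^{\mathbb Z}e_2^{\mathbb Z}$ acts by $e_1^ie_2^j\cdot b=\gamma_1^{-i}b\gamma_2^j$.

Let $T$ be the norm-one torus of $L/F$. Let $\mathrm{sgn}$ be the product of the two signs on $T(F_\infty)=(\mathbb R^\times)^2$. An element $\lambda$ of $T(F)$ or $T(F_\infty)$ acts as $b\mapsto\beta_1^{-1}b\beta_2$, where $\beta_i$ fixes $\tau_i,\tau_i'$ and $\det\beta_1=\det\beta_2$ has sign $\mathrm{sgn}(\lambda)$.

For $\det b>0$, put $s(b)=\mathfrak g_1\cdot b\mathfrak g_2$. The ratio of the two conjugates of $Q(x)$ is minus the cross-ratio of the four endpoints. Hence $s(x)\ne0$ exactly when $Q(x)\gg0$. Also $s(\lambda x)=\mathrm{sgn}(\lambda)s(x)$. Define
$$n_1(b)=\sum_i i\,(\gamma_1^i\{\infty,\gamma_1\infty\}\cdot b\mathfrak g_2),\qquad n_2(b)=\sum_j j\,(\mathfrak g_1\cdot b\gamma_2^j\{\infty,\gamma_2\infty\}),$$
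$$X(b)=x(b)^{s(b)}e_1^{n_1(b)}e_2^{n_2(b)}.$$
Since $n_i(e_ib)=n_i(b)-s(b)$, the element $X(b)\in L^\times$ depends only on the $\mathcal U$-orbit of $b$.

**Proposition 1.** $\displaystyle 2\log J_m=\lim_{n\to\infty}\sum_{b\in M_{mp^{2n}}/\mathcal U}\log X(b)$.

*Proof.* We first recall why the product defining $\hat J_m$ converges. The degree of the part of its divisor above one vertex of the Bruhat–Tits tree is an integer-valued modular symbol for a conjugate of $\mathrm{SL}_2(\mathbb Z)$, so it is zero. Step $n$ adds the vertices at distance $2n+\mathrm{ord}_pm$ from the standard vertex. On a fixed affinoid, their normalised contribution is therefore $1+O(p^{2n})$.

The twelfth powers of the lifts also converge, because $\mathrm{SL}_2(\mathbb Z)$ is generated by elements of orders $4$ and $6$. So it suffices to evaluate the lift of the finite product for one determinant $m$.

Choose a generic point $z_1$ on the standard $\mathrm{SL}_2(\mathbb Z)$-invariant tree in the complex upper half-plane. Let $P_\gamma$ be the path in this tree from $z_1$ to $\gamma z_1$. Choose a generic $z_2\in\mathfrak g_2$, and put $l_b(v)=\det(v,bv_2)$. Since $P_{\gamma\gamma'}=P_\gamma+\gamma P_{\gamma'}$ as chains,
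$$A(\gamma)=\prod_{b\in M_m}l_b^{\,P_\gamma\cdot b[z_2,\gamma_2z_2]}$$
is a cocycle. Its degree is a homomorphism $\mathrm{SL}_2(\mathbb Z)\to\mathbb Z$, hence zero. Put
$$B=\prod_{b\in M_m/\gamma_2^{\mathbb Z}}l_b^{\,[\infty,z_1]\cdot b\mathfrak g_2}.$$
Comparing divisors, $A(\gamma)B/\gamma B$ lifts the square of the finite product. Its value at $(\gamma_1,\tau_1)$ is $A(\gamma_1)(v_1)\,e_1^{\deg B}$.

Collect the factors by $\mathcal U$-orbits. The orbit of $b$ contributes $x(b)^{s(b)}$. Since $\{\infty,\gamma_1\infty\}$ is homologous to $P_{\gamma_1}+(1-\gamma_1)[\infty,z_1]$, its exponent of $e_1$, including its share of $\deg B$, is $n_1(b)$. The same summation by parts shows that the total exponent of $e_2$ is
$$\sum_{b\in M_m/\mathcal U}n_2(b)-\sum_{b\in M_m}P_{\gamma_1}\cdot b[\infty,z_2].$$
The last sum is again the value of a homomorphism $\mathrm{SL}_2(\mathbb Z)\to\mathbb Z$, so it vanishes. ∎

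Call a Schwartz function on $V(\mathbb A_f)$ *unramified at $\ell$* if $\mathrm{SL}_2(\mathbb Z_\ell)$ fixes it in the Weil representation of $(V,\det)$. The characteristic function of an even self-dual lattice is unramified everywhere.

Let $\Phi$ be an $e_2$-invariant Schwartz function. For a cusp $r$ represented by $v_r\in\mathbb Q^2$ and for $y\in K_2$, define $b_{r,y}\in V$ by $b_{r,y}v_2=yv_r$. Put
$$C_1(\Phi,r)=\pm\tfrac14\sum_{y\in K_2^\times/e_2^{\mathbb Z}}\Phi(b_{r,y})\,\mathrm{sign}(Ny)\,|Ny|^{-s}\Big|_{s=0},$$
with a fixed sign determined by the orientations.

**Lemma 2.** *The series*
$$E_1(\Phi;r,r')=C_1(\Phi,r)-C_1(\Phi,r')+\sum_{b\in V^+/e_2^{\mathbb Z}}\Phi(b)\,(\{r,r'\}\cdot b\mathfrak g_2)\,q^{\det b}$$
*is a modular form of weight two. Its level involves only primes at which $\Phi$ is ramified. If $\Phi$ is integer-valued with $p$-component $1_{\Lambda_p}$, then $C_1(\Phi,r)$ is rational, and is $p$-adically bounded independently of $\Phi$.*

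*Proof.* Using $\mathrm{SL}_2(\mathbb Q)$, reduce to $\{r,r'\}=\{0,\infty\}$. Write $bv_2=(y_1,y_2)^t$ and $\mu=y_1y_2'/(\tau_2-\tau_2')$. Then $\det b=\mathrm{tr}\,\mu$. The intersection number is a fixed sign times $\mathrm{sign}(Ny_2)$ if $\mu\gg0$, and is zero otherwise.

The series, including its constant term, is thus the diagonal restriction of Hecke's holomorphic Eisenstein series of weight $(1,1)$ over $K_2$ [He]. This Eisenstein series is attached to a partial Fourier transform of $\Phi$. That transform intertwines the Weil representation with the linear action of $\mathrm{SL}_2$, which gives the level.

Finally, $4C_1(\Phi,r)$ is an integer combination of partial zeta values at $0$, of conductors prime to $p$. By [CS], such a value becomes integral after multiplication by the number of roots of unity in the ray class field. That field is unramified at $p$, so the $p$-part of this number is at most $2$. ∎

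By symmetry we obtain $C_2$ and $E_2$ for $e_1$-invariant functions, using $\mathfrak g_1\cdot b\{r,r'\}$. For $\mathcal U$-invariant $\Phi$, set
$$Z(\Phi)=\sum_{i=1}^2C_i(\Phi,\infty)\log e_i+\sum_{b\in V^+/\mathcal U}\Phi(b)\log X(b)\,q^{\det b}.$$
For a lattice $\Lambda'$, write $Z(\Lambda')=Z(1_{\Lambda'})$.

**Lemma 3.** *If $\Lambda'\in T(\mathbb A_{F,f})\Lambda$ and $\lambda\in T(F)$, then $Z(\lambda\Lambda')=\mathrm{sgn}(\lambda)Z(\Lambda')$. If $\mathbf y$ is a finite idele of $L$ with Artin symbol $g$, then $Z((\mathbf y/\bar{\mathbf y})^{-1}\Lambda)$ is the series $Z(\Lambda)$ of the pair $(\tau_1^g,\tau_2^g)$.*

*Proof.* Each $E_i(1_{\Lambda'};r,r')$ has weight two and level one, so it vanishes. In particular,
$$\sum_{b\in(\Lambda'\cap V^+)/\mathcal U}s(b)\,q^{\det b}=0.\tag{2.1}$$
Changing the base cusp in $n_i$ and $C_i$ changes $Z(\Lambda')$ by multiples of these vanishing series. Rescaling $x$ changes it by a multiple of (2.1). Thus $Z(\Lambda')$ is independent of both choices.

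Both assertions now follow by transport through $b\mapsto\beta_1^{-1}b\beta_2$. Negative determinants reverse the signs of all intersection numbers and of the $C_i$. For the second assertion, use $\Lambda=(\mathbb Z+\mathbb Z\tau_1)(\mathbb Z+\mathbb Z\tau_2)$ and
$$\mathbf y/\bar{\mathbf y}=N_{L/K_1}(\mathbf y)\,N_{L/K_2}(\mathbf y)\,/\,N_{L/\mathbb Q}(\mathbf y).\tag{2.2}$$
This proves the lemma. ∎

## 3. Theta series and auxiliary primes

We have $p=\mathfrak p\mathfrak p'$ in $F$. Both primes are inert in $L$, and the primes $\mathfrak P,\mathfrak P'$ above them split completely in $H$. Let $\mathfrak P_0\mid\mathfrak P\mid\mathfrak p$ be the primes of $H,L,F$ given by our embedding. Note that $\Lambda_p=\mathcal O_{L,p}$ and that $\delta$ is a unit at $p$. Every element of $\mathrm{Gal}(H/F)$ outside $\mathrm{Gal}(H/L)$ is an involution, and acts on $\mathrm{Gal}(H/L)$ by inversion.

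### Characters

Let $T_\Lambda\subset T(\mathbb A_{F,f})$ be the stabiliser of $\Lambda$. Let $\mathcal C\ni1$ be a set of representatives for the finite group $T(F)\backslash T(\mathbb A_{F,f})/T_\Lambda$. Consider the characters $\psi$ of $T(F)\backslash T(\mathbb A_F)/T_\Lambda$ with infinite component $\mathrm{sgn}$.

If there are none, some element of $T(F)\cap T_\Lambda$ has sign $-1$. Then all the series in Lemma 3 vanish, as does (7.1), and Theorem A holds with $u_m=1$. Otherwise put
$$Z_\psi=\sum_{t\in\mathcal C}\psi(t)Z(t^{-1}\Lambda).$$
By Lemma 3,
$$|\mathcal C|\,Z(t^{-1}\Lambda)=\sum_\psi\psi(t)^{-1}Z_\psi.\tag{3.1}$$

Fix $\psi$. By (2.2), the character $\varphi(\mathbf y)=\psi(\mathbf y/\bar{\mathbf y})$ factors through $\mathrm{Gal}(H/L)$. It is totally odd, hence nontrivial. By Tate's theorem on lifting projective representations, $\psi$ extends to a finite order Hecke character of $L$. After a twist from $F$, supplied by Grunwald–Wang, we may assume $\psi_{\mathfrak P}=\psi_{\mathfrak P'}=1$.

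The representation $\rho=\mathrm{Ind}_L^F\psi$ is irreducible and totally odd. Choose $\iota$ in the decomposition group at $\mathfrak p$ given by our embedding, lifting $\mathrm{rec}_{\mathfrak p}(p)$. Choose a basis with
$$\rho|_{G_L}=\mathrm{diag}(\psi,\bar\psi),\qquad\rho(\iota)=\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
Here $\bar\psi$ is the $L/F$-conjugate of $\psi$, so $\varphi=\psi/\bar\psi$.

### Fixed data and conventions

Let $B/F$ be the totally definite quaternion algebra split at all finite places. Choose an ideal $\mathfrak n$ prime to $p$, divisible by the conductor of $\rho$, such that all the groups
$$(B^\times\cap g\,\mathbb A_{F,f}^\times U_0(\mathfrak n)g^{-1})/F^\times\tag{3.2}$$
are trivial. This is possible: at level one their nontrivial elements generate finitely many quadratic extensions of $F$, and it suffices to include in $\mathfrak n$ a large inert prime for each.

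Let $S$ be the set of places of $F$ above a large finite set of rational primes different from $p$. We require that $S$ contain the support of $\mathfrak n$ and $D_1D_2$, and that the elements of $\mathcal C$ be supported in $S$. We also require that $\Lambda_v=\mathcal O_{L,v}$ and $\delta\in\mathcal O_v^\times$ outside $S$, and that $L$ have trivial $S$-class group. The function $1_{\Lambda_S}$ is a finite sum of pure tensors, and products over $v\in S$ are understood multilinearly.

Let $E\subset\mathbb C$ be a sufficiently large number field. Transport coefficients through an **arbitrary** isomorphism $\jmath:\mathbb C\cong\bar{\mathbb Q}_p$, and write $\log$ for $\jmath\otimes\log$ on $E\otimes H^\times$. Let $E_p$ be a finite extension of $\mathbb Q_{p^2}$ containing $\jmath(E)$, with ring of integers $\mathcal O$.

An integer $k$ will tend to infinity. *Bounded* means integral after multiplication by $p^C$, and $A\approx A'$ means $A-A'\in p^{k-C}\mathcal O$, coefficientwise. Constants $C$ are always independent of $k$ and of all running variables. We write $\epsilon$ for a dual number, so $\epsilon^2=0$.

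### Fourier expansions

We use the following facts from [JL]. For a generic representation of $\mathrm{GL}_2(F_v)$ with parameter $r$, let $\mathcal K(r)$ be its Kirillov model multiplied by $|y|^{-1/2}$. If $r=\mu_1\oplus\mu_2$, this space contains $\mu_i(y)1_{\mathcal O_v}(y)$.

Take a cuspidal Hilbert eigenform of parallel weight $w$, with local parameters $r_v$ normalised so that Frobenius traces are Hecke eigenvalues. For any $W_v\in\mathcal K(r_v)$, almost all normalised spherical,
$$\sum_{\nu\gg0}\prod_vW_v(\nu)\,q^{\mathrm{tr}\,\nu}\tag{3.3}$$
is the diagonal restriction of a Hilbert cusp form. It is therefore a cusp form of weight $2w$, and it depends $\mathrm{SL}_2(\mathbb A_f)$-equivariantly on $\bigotimes W_v$.

The representation $\rho$ corresponds to an eigenform of weight one. The theta map
$$\Phi_v\longmapsto W_v(y)=\int_{Q(x)=y}\Phi_v(x)\psi_v(x)\,dx\in\mathcal K(\rho_v)\tag{3.4}$$
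is $\mathrm{SL}_2(F_v)$-equivariant. The integral uses a Haar measure on $T(F_v)$. We choose rational volumes, with $\mathrm{vol}\,T(\mathcal O_v)=1$ outside $S$ and $\mathrm{vol}\,T_\Lambda=[T(F)\cap T_\Lambda:\mathcal U]$. From now on $W_v$ denotes the image of $1_{\Lambda_v}$.

### Auxiliary primes

**Lemma 4.** *For each large $k$ there is a set $\mathcal Q$, of size independent of $k$, of primes $\mathfrak q=\mathfrak Q\bar{\mathfrak Q}$ of $F$ with $N\mathfrak q\equiv1\pmod{p^k}$ and $\varphi(\mathfrak Q)\neq1$. They lie above distinct rational primes that split completely in $L$ and avoid any given finite set. There is also a character $\eta:\mathbb A_L^\times/L^\times\to p^{-C}\mathcal O/p^k\mathcal O$ such that:*

1. *$\eta_{\mathfrak P}=\log$, and $\eta$ is locally zero at $\mathfrak P'$, at infinity and above $S$.*
2. *$\eta$ is unramified outside $\mathfrak P$ and the primes $\mathfrak Q$.*
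3. *On $\prod\mathcal O_{\mathfrak Q}^\times$ it is a sum of characters $\eta^{(1)}+\eta^{(2)}$, with $\eta^{(i)}(e_i)=-\log e_i$ and $\eta^{(i)}(e_{3-i})=0$.*

*Proof.* Let $\mathcal E$ be the group of units of $L$ away from $S$ and $p$, of rank $d$. On $\mathcal E$, write $-\log=\lambda_1+\lambda_2$ for homomorphisms $\lambda_i:\mathcal E\to E_p$ with $\lambda_i(e_{3-i})=0$.

Since $H/\mathbb Q$ is unramified at $p$, some $g_0\in G_{L(\mu_{p^\infty})}$ has $\varphi(g_0)\ne1$. By Kummer theory, there are $h_1,\dots,h_d\in G_{H(\mu_{p^\infty})}$ whose images span an open subgroup of $\mathrm{Hom}(\mathcal E,\mathbb Z_p(1))$. Choose primes $\mathfrak Q$ of degree one with Frobenius elements $g_0,g_0h_1,\dots,g_0h_d$ in $H(\mu_{p^{2k}},\mathcal E^{1/p^{2k}})$.

Their power residue symbols span a subgroup of bounded index in $\mathrm{Hom}(\mathcal E,\mathbb Z/p^{2k})$. Hence $\lambda_i\bmod p^k$ is the restriction of a bounded character $\eta^{(i)}$ of $\prod\mathcal O_{\mathfrak Q}^\times$. The prescribed local characters now sum to zero on $\mathcal E$. They define $\eta$, because the $S$-class group is trivial. ∎

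We choose the rational primes below $\mathcal Q$ outside $S$, and disjoint for different $k$. Put
$$\tilde\psi=\psi(1+\epsilon\eta),\qquad\kappa=\eta|_{\mathbb A_F^\times},\qquad A_k=\prod_{\mathfrak q\in\mathcal Q}(1-\varphi(\mathfrak Q)).$$
Both $A_k$ and $A_k^{-1}$ are bounded.

For $\mathfrak q\in\mathcal Q$, with uniformiser $\varpi$, use coordinates $(x_1,x_2)$ on $L_{\mathfrak Q}\times L_{\bar{\mathfrak Q}}$. Set
$$\Phi_{\mathfrak q}=1_{\mathcal O_{\mathfrak q}\times\mathcal O_{\mathfrak q}}-1_{\varpi\mathcal O_{\mathfrak q}\times\varpi^{-1}\mathcal O_{\mathfrak q}}=1_{\mathcal O_{\mathfrak q}^\times\times\mathcal O_{\mathfrak q}}-1_{\varpi\mathcal O_{\mathfrak q}\times\varpi^{-1}\mathcal O_{\mathfrak q}^\times}.$$
Define a unit $x^\flat$ to be $x_1$ on the first set of the last expression, and $(\varpi x_2)^{-1}$ on the second. Then $(ux)^\flat=u_{\mathfrak Q}x^\flat$ for $u\in T(\mathcal O_{\mathfrak q})$.

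Let $\Phi$ have these components at $\mathcal Q$ and agree with $1_\Lambda$ elsewhere. Obtain $\tilde\Phi$ from $\Phi$ by multiplying by $1-\epsilon\log x$ at $\mathfrak p$, and by $1-\epsilon\eta_{\mathfrak Q}(x^\flat)$ at each $\mathfrak q$. Let $\tilde W_v$ be the integral (3.4) for $\tilde\Phi_v\tilde\psi_v$.

Then $\tilde W_v=W_v$ for $v\in S$. For $v\mid p$, the function $\tilde W_v=W_v$ is the indicator of $\mathrm{ord}_vy\in2\mathbb Z_{\ge0}$. Writing $\tilde\psi_{\mathfrak q}=(\tilde\chi_1,\tilde\chi_2)$, direct integration gives
$$\tilde W_{\mathfrak q}(y)=\big(\tilde\chi_2(y/\delta)-\tilde\chi_2(\varpi)^{-1}\tilde\chi_1(\varpi y/\delta)\big)1_{\mathcal O_{\mathfrak q}}(y).\tag{3.5}$$
Modulo $\epsilon$ this equals $(1-\varphi(\mathfrak Q))W_{\mathfrak q}(y)$.

**Proposition 5.** *There are a fixed sign $\varsigma$ and classical forms $\mathcal E_k$ of weight two, whose level involves only the primes below $\mathcal Q$, such that*
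$$\varsigma\sum_{\nu\gg0}\prod_v\tilde W_v(\nu)\,q^{\mathrm{tr}\,\nu}\approx-\epsilon\,(A_kZ_\psi+\mathcal E_k).$$

*Proof.* The group $T(F_\infty)$ permutes the components of $\{Q\gg0\}$ transitively. So $s=\varsigma\psi_\infty$ on this set, for some sign $\varsigma$. For global $x$ this reads $s(x)=\varsigma\tilde\psi_f(x)$.

Put $\Psi(x)=\sum_{t\in\mathcal C}\psi(t)\Phi(tx)$. The function $\tilde\Phi\tilde\psi_f$ is $T_\Lambda$-invariant, and $\eta(t)=0$ for $t\in\mathcal C$. Unfolding the integrals and using the Hasse norm theorem, the left side becomes
$$\sum_{x\in V^+/\mathcal U}s(x)\Psi(x)\Big(1-\epsilon\big(\log x+\eta^{(1)}(x^\flat)+\eta^{(2)}(x^\flat)\big)\Big)q^{\mathrm{tr}\,Q(x)}.\tag{3.6}$$
The function $\Psi$ is a combination of characteristic functions of lattices in $T(\mathbb A_{F,f})\Lambda$. So the $\epsilon^0$-term vanishes by (2.1). The first expression for $\Phi_{\mathfrak q}$ and Lemma 3 give $Z(\Psi)=A_kZ_\psi$.

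Lift the values of $\eta^{(i)}$ to $p^{-C}\mathcal O$ by a set-theoretic section, and put $\Psi_i(x)=\Psi(x)\eta^{(i)}(x^\flat)$. This is a bounded Schwartz function, unramified away from the primes below $\mathcal Q$. It is invariant under $e_{3-i}$, and
$$\Psi_i(e_ix)\approx\Psi_i(x)-\Psi(x)\log e_i.$$
Lemma 2 therefore applies to $\Psi_i$. Summing over the powers of $e_i$ gives
$$E_i(\Psi_i;\infty,\gamma_i\infty)\approx-C_i(\Psi,\infty)\log e_i+\sum_{b\in V^+/\mathcal U}\big(s(b)\Psi_i(b)-n_i(b)\Psi(b)\log e_i\big)q^{\det b}.$$
For the constant term we used the boundedness assertion of Lemma 2.

Let $\mathcal E_k$ be the sum of these two forms. In $Z(\Psi)+\mathcal E_k$, all terms involving $C_i$ and $n_i$ cancel. What remains is minus the $\epsilon$-coefficient of (3.6). ∎

## 4. An ordinary deformation

We consider cuspidal Hilbert eigenforms $\Pi$ of parallel weight $w>2$ and level dividing $\mathfrak np^\infty\prod\mathfrak q$. They are assumed ordinary at $p$, and come with eigenvalues $U_v$ for $v\mid p$ and $v\in\mathcal Q$.

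By [C, T, W], they have Galois representations $\rho_\Pi$ compatible with $\Pi_v$ at all $v\nmid p$. For $v\mid p$ or $v\in\mathcal Q$, the restriction $\rho_\Pi|_{G_v}$ has an unramified quotient line on which Frobenius acts by $U_v$. Thus, for a Frobenius lift $F_v$ and $n$ in inertia,
$$(U_v\rho_\Pi(F_v)-\det\rho_\Pi(F_v))(\rho_\Pi(n)-1)=0.\tag{4.1}$$

For a prime $\mathfrak V$ of $H$, choose a generator $u$ of $\mathfrak V^h$, where $h$ is the class number of $H$. Put
$$\mathbf u_{\mathfrak V}=\frac1h\sum_{g\in\mathrm{Gal}(H/L)}\varphi(g)\otimes g\iota(u)\in E\otimes H^\times.$$
Then $g\mathbf u_{\mathfrak V}=\varphi(g)^{-1}\mathbf u_{\mathfrak V}$. For $\mathfrak V\mid p$, we let $\mathrm{Frob}_{\mathfrak V}$ mean $\mathrm{rec}_{\mathfrak V}(p)$.

Fix $\alpha=\pm1$. Suppose that, for each $k$, we are given an $\mathcal O$-algebra $\mathbb T$ of functions on a set of such eigenforms. Assume it contains the $U_v$ and the traces and determinants $\mathrm{tr}(g),\det(g)$ of $\rho_\Pi(g)$. A *deformation datum* is a continuous homomorphism $a:\mathbb T\to\mathcal O$ together with a bounded continuous linear map $\partial:\mathbb T\to E_p$ satisfying
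$$\partial(xy)\approx a(x)\partial y+a(y)\partial x,\qquad a(\mathrm{tr}\,g)\approx\mathrm{tr}\rho(g),\qquad\partial\det(g)\approx\kappa(g)\det\rho(g),$$
$$a(U_{\mathfrak p})\approx1,\qquad a(U_{\mathfrak p'})\approx\alpha,\qquad a(U_{\mathfrak q})\approx\psi(\bar{\mathfrak Q}).$$

**Lemma 6.** *Every deformation datum satisfies*
$$\partial\,\mathrm{tr}(g)\approx\begin{cases}\psi(g)\eta(g)+\bar\psi(g)\bar\eta(g),&g\in G_L,\\ \rho(g)_{21}\,c(g^2),&g\notin G_L.\end{cases}$$
*Up to $\approx$, the function $c$ is a homomorphism on $G_H$, unramified away from $\mathfrak P$, with*
$$c(gng^{-1})=\varphi(g)c(n)\quad(g\in G_L),\qquad c(\mathrm{Frob}_{\mathfrak V})=\log\mathbf u_{\mathfrak V}.$$
*If we instead take $\mathcal Q=\emptyset$ and $\eta=\kappa=0$, then $\partial\,\mathrm{tr}\approx0$.*

*Proof.* **A cocycle.** Extend the trace linearly to $E_p[G_F]$, and let $\mathfrak a$ be the kernel of $\rho$ on this algebra. Fix $g_1,\dots,g_4$ whose images under $\rho$ span $M_2(E_p)$. Any $5\times5$ Gram determinant of $2\times2$ matrices vanishes. This gives an identity
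$$\Delta\,\mathrm{tr}(YY')=\sum_{i,j}\Delta_{ij}\,\mathrm{tr}(Yg_i)\,\mathrm{tr}(g_jY'),\qquad\Delta=\det(\mathrm{tr}(g_ig_j)),$$
with $\Delta_{ij}\in\mathbb T$. Since $a(\Delta)^{-1}$ is bounded, we get $\partial\,\mathrm{tr}(YY')\approx0$ for bounded $Y,Y'\in\mathfrak a$.

Matrix units lift modulo a square-zero ideal. So there is a linear section $\sigma:M_2(E_p)\to E_p[G_F]$, independent of $k$, which is unital and is multiplicative modulo $\mathfrak a^2$. For $Y\in\mathfrak a$, define a matrix $m(Y)$ by
$$\mathrm{tr}(m(Y)N)=\partial\,\mathrm{tr}(Y\sigma(N))\qquad(N\in M_2(E_p)).$$
On bounded elements, $m$ is a bimodule map up to $\approx$. Hence $\xi(g)=m(g-\sigma\rho(g))\rho(g)^{-1}$ satisfies
$$\xi(gg')\approx\xi(g)+\rho(g)\xi(g')\rho(g)^{-1}.$$
The algebra $M_2(E_p)$ is spanned by $1$ and commutators, so $\partial\,\mathrm{tr}(\sigma\rho(g))\approx0$. Using also $2\det(g)=\mathrm{tr}(g)^2-\mathrm{tr}(g^2)$, we obtain
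$$\partial\,\mathrm{tr}(g)\approx\mathrm{tr}(\xi(g)\rho(g)),\qquad\mathrm{tr}\,\xi\approx\kappa.$$
Both $\xi_{11}|_{G_L}$ and $c:=\xi_{12}|_{G_H}$ are homomorphisms modulo $p^{k-C}$. We regard them as idele class characters. The cocycle relation gives the stated equivariance of $c$ and the formula for $g\notin G_L$.

**Inertia away from $p$.** Outside $S$, $\mathcal Q$ and $p$, the cocycle vanishes on inertia. Above $S$ both characters are $\approx0$ on local units, because the pro-$p$ quotients of these unit groups are fixed finite groups. They are also $\approx0$ at infinity.

Let $n$ lie in inertia at $\mathfrak Q$. The tame relation and $N\mathfrak q\approx1$ show that $\xi(n)$ commutes with $\rho(F_{\mathfrak q})$ up to $\approx$. As $\varphi(\mathfrak Q)\ne1$, it is diagonal up to $\approx$. Differentiating the trace identities implied by (4.1) gives
$$\big(a(U_v)\rho(F_v)-\det\rho(F_v)\big)\xi(n)\approx0.\tag{4.2}$$
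At $v=\mathfrak q$ this forces $\xi(n)\approx\mathrm{diag}(\kappa(n),0)$. Thus $\eta'=\xi_{11}-\eta$ is $\approx0$ on all local units away from $p$.

**The diagonal.** The equation $\mathrm{tr}\,\xi\approx\kappa$ says that $\eta'(x\bar x)\approx0$ for $x\in\mathcal O_{L,p}^\times$. So $\eta'_p\approx0$ on $\mathcal O_{F,p}^\times$. Global reciprocity gives $\eta'_p(e_i)\approx0$. Now
$$L\otimes\mathbb Q_p=(F\otimes\mathbb Q_p)\oplus\mathbb Q_p\sqrt{D_1}\oplus\mathbb Q_p\sqrt{D_2},$$
and $\log e_i$ is a nonzero element of $\mathbb Q_p\sqrt{D_i}$. Hence $\mathcal O_{F,p}^\times$, $e_1$ and $e_2$ topologically generate a subgroup of finite index in $\mathcal O_{L,p}^\times$. By finiteness of the class group, $\eta'\approx0$. This proves the formula on $G_L$.

**The off-diagonal entry.** At $\mathfrak p'$, equation (4.2) makes $\xi_{12}(n)$ a unit multiple of a diagonal entry, so $c\approx0$ on inertia. At $\mathfrak p$ it gives $\xi_{12}(n)\approx-\xi_{22}(n)$. Thus $c(x)\approx-\log\iota(x)$ on units at $\mathfrak P_0$. By equivariance, $c(x)\approx-\varphi(g)\log\iota g^{-1}(x)$ on units at $g\mathfrak P_0$.

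Apply global reciprocity to the generator $u$ of $\mathfrak V^h$. Since $\iota g^{-1}=g\iota$ and $\log p=0$, we obtain $c(\mathrm{Frob}_{\mathfrak V})\approx\log\mathbf u_{\mathfrak V}$.

When $\eta=0$, the same argument shows that $c$ is unramified everywhere, so $c\approx0$. ∎

**Proposition 7.** *There is a deformation datum in which $\mathbb T$ is finite and free over $\mathcal O$. Its eigenforms all have one weight $w\equiv1\pmod{2(p-1)p^k}$, and their characters are $\det\rho$ times characters factoring through $\kappa$.*

*Proof.* Put $\omega=\det\rho$. We use the following results of Hida and Wiles [H1, W]. The ordinary Hecke algebra $\mathbb T_\infty$ of parallel weight, tame level $\mathfrak n$ and character $\omega$, generated by the good Hecke operators and $U_{\mathfrak p},U_{\mathfrak p'}$, is finite, reduced and torsion-free over the Iwasawa algebra. Its points of integer weight $w>2$ are the classical ordinary eigensystems. The weight one form attached to $\rho$, stabilised with $(U_{\mathfrak p},U_{\mathfrak p'})=(1,\alpha)$, also defines a point $a_1$.

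By the last assertion of Lemma 6, a derivation at $a_1$ over the Iwasawa algebra kills all traces. It also kills $U_{\mathfrak p}$ and $U_{\mathfrak p'}$, which at $a_1$ are simple roots of Frobenius polynomials. So $\mathbb T_\infty[1/p]$ is unramified over weight space at $a_1$. Being torsion-free, it is étale there.

Over a small closed disc about weight one, it therefore splits off a factor isomorphic to the disc. For $w$ close enough to $1$, we obtain an eigenform $f_w$ over $\mathcal O$ whose eigenvalues are congruent to $a_1$ modulo $p^k$. Moreover, if $\pi_w$ is the projector onto its eigenspace, then $p^C\pi_w$ is an integral Hecke operator, with $C$ independent of $w$. By Chebotarev, this operator can be written without the Hecke operators at $\mathcal Q$.

Let $R$ be the group ring over $\mathcal O$ of the finite $p$-group $\mathrm{im}\,\kappa$. Consider the $R$-valued automorphic forms on $B^\times$ of weight $w$, character $\omega[\kappa]$ and level $U_0(\mathfrak n\mathfrak p^r\mathfrak p'\prod\mathfrak q)$, with $r$ large. Since the groups (3.2) are trivial, they form a free $R$-module whose formation commutes with base change. Its ordinary part $M$ is a direct summand, hence is also free over the local ring $R$.

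Let $\mathbb T^\natural$ be the Hecke algebra of $M$, including the $U_v$ for $v\mid p$ and $v\in\mathcal Q$. Let $\mathbb T$ be its reduced quotient. By Jacquet–Langlands, $\mathbb T$ is an algebra of functions on Hilbert eigenforms of the required kind.

Let $\alpha_{\mathfrak q}\approx\psi(\bar{\mathfrak Q})$ and $\beta_{\mathfrak q}\approx\psi(\mathfrak Q)$ be the Hecke roots of $f_w$. Let $a$ be the eigensystem of $f_w$ with $U_{\mathfrak q}=\alpha_{\mathfrak q}$. Put
$$\mathbf t=p^C\pi_w\prod_{\mathfrak q\in\mathcal Q}(U_{\mathfrak q}-\beta_{\mathfrak q})\big(U_{\mathfrak q}^2-\omega(\mathfrak q)N\mathfrak q^{w-2}\big)\in\mathbb T^\natural.$$
Since $\varphi(\mathfrak Q)\neq1$ and $|\mathcal Q|$ is fixed, $a(\mathbf t)^{-1}$ is bounded.

The forms in $M\otimes_RE_p$ are ordinary with character unramified at $p$, so their level at $p$ divides $p$. The last factors of $\mathbf t$ kill the forms that are new at some $\mathfrak q$. Thus $\mathbf t$ acts on $M\otimes_RE_p$ as $a(\mathbf t)$ times the projector onto the $a$-eigenspace. The dimension $d\ge1$ of this eigenspace is at most the number of divisors of $\mathfrak n$.

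Base change $M$ along $R\to(\mathcal O/p^k)[\epsilon]$, $[x]\mapsto1+\epsilon p^Cx$, to obtain a free module $\tilde M$. For $h\in\ker a$ we have $\mathbf th\tilde M\subset\epsilon\tilde M$. So we can define $\partial_0:\mathbb T^\natural\to\mathcal O/p^k$ by
$$\mathrm{Tr}\big(\mathbf t^2(h-a(h))\mid\tilde M\big)=\epsilon\,\partial_0(h).$$
This map kills $1$ and $(\ker a)^2$, so it is a derivation. It kills nilpotents, because the trace can first be computed over the reduced ring $R$. Finally,
$$\partial_0[x]=p^Ca(\mathbf t)^2d\cdot x.$$
Lift $\partial_0$ to a linear map $\mathbb T\to\mathcal O$ and divide by $p^Ca(\mathbf t)^2d$. The result is the required $\partial$. ∎

## 5. Fourier coefficients of the deformation

Write $\tilde a=a+\epsilon\partial$, extended $E_p[\epsilon]$-linearly. We construct bounded functions
$$\mathbf W_v:F_v^\times\to\mathbb T[1/p][\epsilon]$$
whose specialisations at eigenforms $\Pi$ lie in the spaces $\mathcal K(\Pi_v)[\epsilon]$.

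### Discarding unwanted eigenforms

We need this property only for those $\Pi$ that have the inertial type of $\rho$ at $S$ and are not twists of Steinberg at $S\cup\mathcal Q$. Indeed, all other $\Pi$ are killed by an element $\mathbf z\in\mathbb T$ with $a(\mathbf z)^{-1}$ bounded.

To construct $\mathbf z$, note that only finitely many inertial types occur at $S$, independently of $k$, because the conductor is bounded. Each wrong type is separated from $\rho$ by the trace of an inertia element. Twists of Steinberg are killed by
$$Nv\cdot\mathrm{tr}(F_v)^2-(1+Nv)^2\det(F_v).$$
At $v\in S$ this is nonzero on $\rho$, which has finite image. At $\mathfrak q$ its $a$-value is $\approx(\psi(\mathfrak Q)-\psi(\bar{\mathfrak Q}))^2$. Take $\mathbf z$ to be the product of all these factors.

### The local functions

For $v\nmid p$, with $\mathfrak V$ a prime of $H$ above $v$, we will arrange that
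$$\tilde a(\mathbf W_v(y))\approx\tilde W_v(y)+\epsilon\,W'_v(y)\log\mathbf u_{\mathfrak V}.\tag{5.1}$$
Here $W'_v$ is $E$-valued and independent of $k$ and $\jmath$. It is locally constant, has bounded support, and **vanishes on $Q(L_v^\times)$**. In particular it is zero if $v$ splits in $L$.

**Good primes.** For $v\notin S\cup\mathcal Q$ with $v\nmid p$, let $\mathbf W_v(y)$ be the Hecke operator $T(v^{\mathrm{ord}\,y})$, or zero if $\mathrm{ord}\,y<0$. For split $v$, (5.1) follows directly from Lemma 6.

For inert $v$ above $\ell$, let $F_v$ lift $\mathrm{rec}_v(\ell)$. The deformed trace of $F_v$ is $\epsilon\rho(F_v)_{21}\log\mathbf u_{\mathfrak V}$, and its deformed determinant is $-\tilde\psi_v(\ell)$. Expanding the Euler factor gives (5.1), with
$$W'_v(y)=\tfrac12(\mathrm{ord}_vy+1)\,\rho(F_v)_{21}\,W_v(y/\ell).\tag{5.2}$$

**Auxiliary primes.** Here $\Pi_{\mathfrak q}$ is a principal series with characters $\chi_2(y)=U_{\mathfrak q}^{\mathrm{ord}\,y}$ and $\chi_1=\det/\chi_2$. Since $a(U_{\mathfrak q})$ is a simple root of the Frobenius polynomial, at bounded distance from the other root, Lemma 6 gives $\tilde a(\chi_i)\approx\tilde\chi_i$. Formula (3.5) is an $E_p[\epsilon]$-combination of the two functions $\tilde\chi_i1_{\mathcal O_{\mathfrak q}}$. Define $\mathbf W_{\mathfrak q}$ as the same combination of the functions $\chi_i1_{\mathcal O_{\mathfrak q}}$.

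**Primes in $S$.** Twist the irreducible summands of $\rho_v$ by unramified characters. This gives a family $r_z$ indexed by a torus of dimension one or two, with $r_1=\rho_v$. Every retained $\Pi_v$ has some $r_z$ as its parameter.

We extend (3.4) to functions $W_z\in\mathcal K(r_z)$ that depend linearly and $\mathrm{SL}_2(\mathcal O_v)$-equivariantly on $\Phi_v$. There are three cases.

(a) If $v$ splits in $L$, use (3.4) with the twisted character.

(b) If $\rho_v$ is irreducible, use $z^{\mathrm{ord}\,y}W_v(y)$.

(c) Otherwise $\psi_v=\mu\circ N$ and $r_z=\mu z_1^{\mathrm{ord}}\oplus\mu\chi z_2^{\mathrm{ord}}$, where $\chi$ is the quadratic character of $L_v/F_v$. Put $W^0(y)=\int_{Q(x)=y}\Phi_v$. Let $\mathsf A_n$ denote averaging over cosets of $\varpi^n\mathfrak d_v^{-1}$, where $\mathfrak d_v$ is the different, and let $\mathsf A_{-1}=0$. Put
$$I(y,Y)=\sum_{n\ge0}Y^n(\mathsf A_n-\mathsf A_{n-1})W^0(y).$$
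For $y\ne0$ this sum is finite, and $I(y,1)=W^0(y)$.

Up to a constant, $I$ is the Whittaker integral of the standard section extending $g\mapsto(g\Phi_v)(0)$. Indeed, passing to that section multiplies the Fourier transform of $W^0$ by $Y^{\max(0,-\mathrm{ord})}$. Therefore both terms of
$$W_z(y)=\tfrac12\mu(y/\delta)\Big(z_1^{\mathrm{ord}\,y}I(y,z_2/z_1)+\chi(y/\delta)\,z_2^{\mathrm{ord}\,y}I(y,z_1/z_2)\Big)$$
lie in $\mathcal K(r_z)$ and are equivariant. We have $W_1=W_v$. When $\chi(y/\delta)=1$, the expression is symmetric in $z_1$ and $z_2$.

In every case $W_z(y)$ is a Laurent polynomial in $z$, with coefficients in a fixed number field, which we include in $E$. These coefficients are $p$-adically bounded uniformly in $y$, because the volumes involved lie in a fixed multiple of $\mathbb Z[1/Nv]$.

We next express $W_z$ through traces. The isomorphism classes of the $r_z$ are the orbits of a group $\Omega$ of order at most two. Replace $W_z$ by $\sum_{o\in\Omega}P(oz)W_{oz}$. If $\Omega$ fixes $1$, take $P=1/|\Omega|$. Otherwise take a Laurent polynomial $P$ that equals $1$ to second order at $1$, and vanishes to second order at the other point of its orbit. This preserves $W_1$. In case (c) it also preserves first derivatives, since there a nontrivial $\Omega$ does not fix $1$.

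An $\Omega$-invariant Laurent polynomial with bounded coefficients is a bounded linear combination of the functions $\mathrm{tr}\,r_z(g)\det r_z(g')$, with $g,g'$ in the Weil group:

- For two characters with unramified ratio, use symmetrised monomials.
- For two characters with ramified ratio, an inertia element separates them.
- In case (b), determinants give the even powers of $z$. If $\Omega$ is trivial, an element of odd degree with nonzero trace gives the odd powers.

Substituting the traces and determinants in $\mathbb T$ defines $\mathbf W_v$.

Now apply Lemma 6, recalling that $\eta$ is zero above $S$. In case (a), $\partial\,\mathrm{tr}\approx0$ on the Weil group. The same holds in case (b): there $\varphi_v\ne1$, so an unramified $\varphi$-equivariant homomorphism is locally $\approx0$. In both cases (5.1) holds with $W'_v=0$.

In case (c), the deformed traces are those of $r_z$ at
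$$z=(1+\epsilon t,\,1-\epsilon t),\qquad t=\zeta f^{-1}\log\mathbf u_{\mathfrak V}.$$
Here $f$ is the residue degree of $\mathfrak V$ over $v$, and $\zeta=\rho(g)_{21}/\mu(g)$ for any local element $g\notin G_L$. This proves (5.1). The symmetry of $W_z$ gives the required vanishing of $W'_v$.

Formula (5.2) remains valid for inert $v\in S$ prime to $D_1D_2$. In that case $W_z$ is $\mathrm{SL}_2(\mathcal O_v)$-invariant. It is therefore a multiple of $\mu(y/\delta)\sum_{i=0}^nz_1^i(-z_2)^{n-i}$, where $n=\mathrm{ord}\,y$, and differentiation gives (5.2).

**Primes above $p$.** Take the Kirillov function of the ordinary vector, $\mathbf W_v(y)=U_v^{\mathrm{ord}\,y}1_{\mathcal O_v}(y)$. Let $F_v$ lift $\mathrm{rec}_v(p)$, with $F_{\mathfrak p}=\iota$. Then $\tilde a(\det F_v)\approx-1$, so the Frobenius polynomial gives $\partial U_v\approx\frac12\partial\,\mathrm{tr}(F_v)$. Hence
$$\tilde a(\mathbf W_{\mathfrak p}(y))\approx\big(1+\tfrac\epsilon2\,\mathrm{ord}_{\mathfrak p}(y)\log\mathbf u_{\mathfrak P_0}\big)1_{\mathcal O_{\mathfrak p}}(y).\tag{5.3}$$
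Only the factor at $\mathfrak p'$ depends on $\alpha$. Its average over $\alpha=\pm1$ satisfies (5.1), with
$$W'_{\mathfrak p'}(y)=\tfrac12\,\mathrm{ord}_{\mathfrak p'}(y)\,\rho(F_{\mathfrak p'})_{21}\,W_{\mathfrak p'}(y/p).$$

### The global form

Let $\mathcal G_k$ be the average over $\alpha=\pm1$ of the $\epsilon$-coefficient of
$$\varsigma\,\tilde a(\mathbf z)^{-1}\sum_{\nu\gg0}\tilde a\Big(\mathbf z\prod_v\mathbf W_v(\nu)\Big)q^{\mathrm{tr}\,\nu}.\tag{5.4}$$
Both $a$ and $\partial$ are linear combinations of evaluations at the finitely many $\Pi$. By (3.3), $\mathcal G_k$ is a classical cusp form of weight $2w$ with bounded coefficients. Equivariance at $S$ shows that it is invariant under $\mathrm{SL}_2(\mathbb Z_\ell)$ for every $\ell$ below $S$. Its level is therefore $\Gamma(N_k)\cap\Gamma_1(p^r)$, where $N_k$ involves only primes below $\mathcal Q$. Enlarge $N_k$ so that $\mathcal E_k$ also has level $\Gamma(N_k)$.

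For $\nu\gg0$, let $\mathrm{Diff}(\nu)$ be the set of finite places $v$ with $\nu\notin Q(L_v^\times)$. It has even cardinality. Each member other than $\mathfrak p$ contributes a factor divisible by $\epsilon$. Define $R(\nu)\in E\otimes H^\times$ by
$$R(\nu)=\varsigma\cdot\begin{cases}\frac12\,\mathrm{ord}_{\mathfrak p}(\nu)\prod_{v}W_v(\nu)\cdot\mathbf u_{\mathfrak P_0},&\mathrm{Diff}(\nu)=\emptyset,\\[2pt] 1_{\mathcal O_{\mathfrak p}}(\nu)\,W'_v(\nu)\prod_{v'\ne v,\mathfrak p}W_{v'}(\nu)\cdot\mathbf u_{\mathfrak V},&\mathrm{Diff}(\nu)=\{\mathfrak p,v\},\\[2pt] 0,&\text{otherwise.}\end{cases}$$
This element is independent of $k$ and $\jmath$. Put
$$Z^\sharp=Z_\psi-\sum_{\nu\gg0}\log R(\nu)\,q^{\mathrm{tr}\,\nu}.$$
Multiplying (5.1) and (5.3) over all places and applying Proposition 5 gives
$$Z^\sharp\approx-A_k^{-1}(\mathcal G_k+\mathcal E_k).\tag{5.5}$$

## 6. Removing the auxiliary level

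We use the following standard facts from [K] and [H2].

- Classical forms of level $\Gamma(N)\cap\Gamma_1(p^r)$ with integral $q$-expansion define functions on the Igusa tower of tame level $N$.
- On a fixed geometric component, such functions are determined modulo $p^j$ by their $q$-expansions.
- An element $d\in\mathbb Z_p^\times$ acts on a classical form by $d^{\mathrm{weight}}$ times the diamond operator.
- The projector $\lim U_p^{n!}$ sends $p$-adic forms of weight two and tame level $\Gamma_1(\ell)$ into $M_2(\Gamma_1(\ell)\cap\Gamma_0(p))$.

**Proposition 8.** *The series $\lim_nU_p^{n!}Z^\sharp$ lies in $M_2(\Gamma_0(p),E_p)$.*

*Proof.* A diamond operator at $p$ multiplies the argument of $\tilde a$ in each term of (5.4) by an element of $\mathbb T$ with $a$-value $1$. Up to $\approx$, this changes $\mathcal G_k$ by a bounded multiple of the $\epsilon^0$-term of (5.4). That term is $\approx0$ by Proposition 5. Also $d^{2w}\approx d^2$. Thus the right side of (5.5) has weight two modulo $p^{k-C}$.

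Multiply (5.5) by a fixed power of $p$ to make it integral. Fix a prime $\ell\ge5$ dividing neither $p$ nor any $N_k$; we may take one below $S$. Add $\Gamma_1(\ell)$-structure to rigidify the moduli problem.

For fixed $j$ and large $k$, the right sides of (5.5) for $k$ and $k+1$ have the same $q$-expansion modulo $p^j$. They therefore agree on the Igusa tower of the combined level. Since $N_k$ and $N_{k+1}$ are coprime, this common function is invariant under $\mathrm{SL}_2(\mathbb Z/N_kN_{k+1})$. It descends to tame level $\Gamma_1(\ell)$ and remains holomorphic at the cusps.

Letting $j\to\infty$ shows that $Z^\sharp$ is a $p$-adic modular form of weight two and tame level $\Gamma_1(\ell)$. Its ordinary projection has level $\Gamma_1(\ell)\cap\Gamma_0(p)$. Two different choices of $\ell$ give level $\Gamma_0(p)$. ∎

A limit of logarithms of algebraic numbers need not be such a logarithm. The next lemma shows that the limit we need is reached at a finite stage.

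**Lemma 9.** *For fixed $m\geq1$, the element*
$$\sum_{\mathrm{tr}\,\nu=mp^{n!}}R(\nu)\in E\otimes H^\times$$
*is independent of $n$ for large $n$.*

*Proof.* Suppose first that $\mathrm{ord}_{\mathfrak p}\nu\ne\mathrm{ord}_{\mathfrak p'}\nu$. Their minimum then equals $\mathrm{ord}_p(mp^{n!})$. So $\nu=p^{n!}\nu_0$, where $\nu_0$ is $p$-integral, totally positive and of trace $m$. The contributing $\nu_0$ have bounded denominators, so they lie in a fixed finite set. Since $p^{n!}\to1$ at the places of $S$, all local factors away from $p$ take the same values at $\nu$ and $\nu_0$ for large $n$.

This treats $\mathrm{Diff}(\nu)=\{\mathfrak p,v\}$ with $v\ne\mathfrak p'$, where the two valuations have opposite parity. In that case $R(\nu)=R(\nu_0)$.

In the two remaining cases, $R(\nu)$ is a fixed element times $\mathrm{ord}_v(\nu)W^p(\nu)$, where $v\mid p$ and $W^p=\prod_{v'\nmid p}W_{v'}$. The sum is over $p$-integral $\nu$ whose two valuations are both even in one case and both odd in the other. Write
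$$\mathrm{ord}_v=\min+(\mathrm{ord}_v-\min),$$
where $\min$ is the smaller of the two valuations. The second term is supported where the valuations differ, and is unchanged by multiplication by $p$. Its contribution stabilises by the first paragraph.

The first term contributes zero. Indeed, for each $j\ge0$,
$$\sum_{\nu\gg0}W^p(p^j\nu)\,W_{\mathfrak p}(\nu)\,W_{\mathfrak p'}(\nu)\,q^{\mathrm{tr}\,\nu}$$
is a series (3.3) for $\rho$. It has level one, because $\mathrm{diag}(p^j,1)$ normalises $\mathrm{SL}_2(\mathbb Z_\ell)$ for $\ell\ne p$. It has weight two, so it vanishes.

Thus $W^p$ sums to zero over the $\nu$ of any given trace whose two valuations lie in $j+2\mathbb Z_{\ge0}$. Subtracting the relations for $j$ and $j+2$ shows that the terms with $\min=j$ sum to zero. ∎

Call the stable value $u_{m,\psi}$.

## 7. Proofs of the main results

**Proof of Theorem A.** Write tensor products additively. For $m\ge1$, put
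$$u_m^E=\frac1{2|\mathcal C|}\sum_\psi u_{m,\psi}\in E\otimes H^\times.$$
Let $u_0\in\mathbb Q\otimes\mathcal U$ be such that $-2\log u_0$ is the constant term of $Z(\Lambda)$. Proposition 1, formula (3.1), Proposition 8 and Lemma 9 show that
$$-\log u_0+\sum_{m\ge1}\big(\log J_m-(\jmath\otimes\log)(u_m^E)\big)q^m\in M_2(\Gamma_0(p),\mathbb C_p).$$
This holds for every embedding $\jmath$ of $E$, while $J_m$, $u_0$ and $u_m^E$ are independent of $\jmath$. Averaging over $\jmath$ proves the main assertion, with
$$u_m=[E:\mathbb Q]^{-1}(\mathrm{Tr}_{E/\mathbb Q}\otimes1)\,u_m^E\in\mathbb Q\otimes H^\times.$$

*Reciprocity.* If $g=\mathrm{rec}(\mathbf y)$ and $t=\mathbf y/\bar{\mathbf y}$, then
$$g\,u_{m,\psi}=\varphi(g)^{-1}u_{m,\psi}=\psi(t)^{-1}u_{m,\psi}.$$
Part 1 follows from (3.1) and Lemma 3.

*Factorisation.* Let $v$ be the prime of $F$ below $\mathfrak L$. Unless $\ell$ is inert in both $K_i$, the prime $v$ splits in $L$, and no $R(\nu)$ involves $\mathfrak L$.

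Suppose that $\ell$ is inert in both. Let $F_{\mathfrak L}\in G_F$ lift $\mathrm{rec}_v(\ell)$ at a place above $\mathfrak L$. Let $\mathbf j$ be the idele of $F$ equal to $p$ at $\mathfrak p$, to $\ell$ at $v$, and to $1$ elsewhere. Choose $\mathbf y\in\mathbb A_L^\times$ and $\delta^*\in F^\times$ with
$$\mathrm{rec}(\mathbf y)=F_{\mathfrak L}\iota\ \text{ in }G_L^{\mathrm{ab}},\qquad\delta^*N_{L/F}(\mathbf y)=\delta\,\mathbf j.$$
The first condition implies that $N_{L/F}(\mathbf y)$ and $\mathbf j$ have the same Artin symbol. Adjusting $\mathbf y$ by the identity component of the idele class group then gives the second.

Put $Q^*(x)=\delta^*x\bar x$. We claim that
$$\boxed{\ \mathrm{ord}_{\mathfrak L}\,u_m=\sum_{\substack{x\in\mathbf y\Lambda/\pm\mathcal U\\ Q^*(x)\gg0,\ \ \mathrm{tr}\,Q^*(x)=m}}s(x/\mathbf y_\infty)\,\frac{\mathrm{ord}_vQ^*(x)+1}{2}.\ }\tag{7.1}$$

The divisor of $\rho(F_v)_{21}\mathbf u_{\mathfrak V}$ is independent of the choice of $\mathfrak V$. So take $\mathfrak V=\iota^{-1}\mathfrak L$ and $F_v=\iota^{-1}F_{\mathfrak L}\iota$. Then $\mathrm{ord}_{\mathfrak L}\mathbf u_{\mathfrak V}=1$ and $\rho(F_v)_{21}=\psi(\mathbf y)$. By (5.2) and the proof of Lemma 9,
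$$\mathrm{ord}_{\mathfrak L}u_{m,\psi}=\varsigma\,\psi(\mathbf y)\sum_{\nu\gg0,\ \mathrm{tr}\,\nu=m}\frac{\mathrm{ord}_v\nu+1}{2}\prod_{v'}W_{v'}(\nu/\mathbf j_{v'}).$$
Unfolding as in Proposition 5 gives
$$\varsigma\,\psi(\mathbf y)\prod_{v'}W_{v'}(\nu/\mathbf j_{v'})=\sum_{t\in\mathcal C}\psi(t)\sum_{\substack{x\in t^{-1}\mathbf y\Lambda/\mathcal U\\ Q^*(x)=\nu}}s(x/\mathbf y_\infty).$$
Summing over $\psi$ retains only $t=1$, which proves (7.1). ∎

The form $\mathrm{tr}\,Q^*$ is the norm form of the indefinite quaternion algebra of discriminant $p\ell$. So (7.1) is a weighted count of geodesic intersections, of the kind predicted in [DV1, Conjecture 3.27]. We have not compared normalisations with that conjecture.

**Proof of Corollary B.** The form in Theorem A is the sum of a cusp form and $-\log u_0$ times an Eisenstein series with rational coefficients. Hence $\sum n_m\log J_m$ lies in $\log(\mathbb Q\otimes H^\times)$. Every element of the kernel of $\log$ on $\mathbb C_p^\times$ has a positive power in $p^{\mathbb Z}$. This proves the first assertion.

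For $p\in\{2,3,5,7,13\}$ there are no cusp forms. If $X_0(p)/w_p$ has genus zero, then $U_p=-w_p=1$ on cusp forms, so $a_1=a_p$. ∎

**Proof of Corollary C.** Conjugating by an element of $\mathrm{GL}_2^+(\mathbb Z[1/p])$, we may assume that $\tau$ has discriminant prime to $p$. Each orbit $\Gamma\sigma_j$ contains $\sigma$ or $p\sigma$ for some $\sigma$ of discriminant prime to $p$.

By the classification in [DV1], $J$ modulo constants comes from a modular symbol whose divisor is a combination of the divisors of the corresponding $\hat J_1$ and $\hat J_p$. Divide by these symbols, after taking a power if necessary. The quotient takes values in invertible analytic functions modulo constants.

By van der Put's description of those functions as harmonic cochains, such symbols embed in the integer-valued modular symbols for $\Gamma_0(p)$. This group has rank one, since $X_0(p)$ has genus zero. So a power of the quotient is a power of $\{r,r'\}\mapsto(z-r)/(z-r')$, whose value at $\tau$ is a unit of $\mathbb Q(\tau)$. Corollary B applies to all the other factors. ∎

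## References

[BD] J. Bellaïche, M. Dimitrov, *On the eigencurve at classical weight 1 points*, Duke Math. J. 165 (2016).

[C] H. Carayol, *Sur les représentations ℓ-adiques associées aux formes modulaires de Hilbert*, Ann. Sci. ENS 19 (1986).

[CS] J. Coates, W. Sinnott, *Integrality properties of the values of partial zeta functions*, Proc. London Math. Soc. 34 (1977).

[D1] M. Daas, *CM-values of p-adic Θ-functions*, Res. Math. Sci. 12 (2025).

[D2] M. Daas, *Beyond the Giampietro–Darmon conjecture*, arXiv:2607.02306.

[DK] S. Dasgupta, M. Kakde, *Brumer–Stark units and explicit class field theory*, Duke Math. J. 173 (2024).

[DLR] H. Darmon, A. Lauder, V. Rotger, *Overconvergent generalised eigenforms of weight one and class fields of real quadratic fields*, Adv. Math. 283 (2015).

[DPV1] H. Darmon, A. Pozzi, J. Vonk, *Diagonal restrictions of p-adic Eisenstein families*, Math. Ann. 379 (2021).

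[DPV2] H. Darmon, A. Pozzi, J. Vonk, *The values of the Dedekind–Rademacher cocycle at real multiplication points*, J. Eur. Math. Soc. 26 (2024).

[DV1] H. Darmon, J. Vonk, *Singular moduli for real quadratic fields: a rigid analytic approach*, Duke Math. J. 170 (2021).

[DV2] H. Darmon, J. Vonk, *p-adic Green's functions for real quadratic geodesics*, Res. Number Theory 11 (2025).

[GZ] B. Gross, D. Zagier, *On singular moduli*, J. reine angew. Math. 355 (1985).

[He] E. Hecke, *Analytische Funktionen und algebraische Zahlen, II*, Abh. Math. Sem. Hamburg 3 (1924).

[H1] H. Hida, *On p-adic Hecke algebras for GL₂ over totally real fields*, Ann. of Math. 128 (1988).

[H2] H. Hida, *p-adic Automorphic Forms on Shimura Varieties*, Springer, 2004.

[JL] H. Jacquet, R. Langlands, *Automorphic Forms on GL(2)*, Lecture Notes in Math. 114, 1970.

[K] N. Katz, *p-adic interpolation of real analytic Eisenstein series*, Ann. of Math. 104 (1976).

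[S] S. Sprehe, *Antisymmetry of real quadratic singular moduli*, arXiv:2603.09764.

[T] R. Taylor, *On Galois representations associated to Hilbert modular forms*, Invent. Math. 98 (1989).

[TW] R. Taylor, A. Wiles, *Ring-theoretic properties of certain Hecke algebras*, Ann. of Math. 141 (1995).

[W] A. Wiles, *On ordinary λ-adic representations associated to modular forms*, Invent. Math. 94 (1988).
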